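\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\operatorname{Pr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\Pois}{\operatorname{Pois}}
\newcommand{\eps}{\varepsilon}

\title[A computational gap in sparse block models]{A statistical--computational gap in sparse stochastic block models from the hardness of noisy parities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is widely believed that in some sparse stochastic block models no efficient algorithm can match the best estimator. We derive this from a standard assumption about a different problem, the hardness of noisy $k$-XOR (sparse LPN) with $N\log^3N$ equations. For every $\eps>0$ we construct a block model with a fixed number of communities, of equal expected size and degree, in which exhaustive search finds the communities as soon as $d\lambda^2\ge\eps$. Under the assumption, polynomial time algorithms beat a random guess exactly when $d\lambda^2>1$, which is the Kesten--Stigum bound. For all $d\lambda^2\le 1/\eps$ we determine the best accuracy attainable in polynomial time. It is attained by two-community belief propagation, and for $d\lambda^2\ge\eps$ it is at most $2\eps$ times the optimal accuracy. The proof is an average-case reduction whose output is, up to vanishing total variation distance, a block model of constant average degree.
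\end{abstract}

\maketitle

\section{Introduction}

In the stochastic block model \cite{HLL83}, vertices carry hidden labels and edges appear independently with probabilities determined by the labels. When the average degree $d$ is constant, only part of the labelling can be recovered. Decelle, Krzakala, Moore and Zdeborov\'a \cite{DKMZ11} predicted how much. Let $\lambda$ be the second eigenvalue of the transition matrix between the labels of neighbors. In their picture, efficient algorithms beat a random guess exactly above the Kesten--Stigum (KS) bound $d\lambda^2=1$, and belief propagation is the best efficient algorithm. In some models there is also a \emph{hard phase}, where exhaustive search does better than any efficient algorithm.

The algorithmic half of this picture is well developed. Efficient recovery above the KS bound was proved in \cite{M14,MNS18,BLM18,AS18}. For two symmetric communities, a variant of belief propagation recovers an optimal fraction of the labels. This was shown for large $d\lambda^2$ in \cite{MNS16} and down to the threshold in \cite{YP22}; see \cite{HHMRS26} for a spectral initialization. Chin and Sly \cite{CS20,CS21} extended optimality to more communities and to asymmetric models, provided the communities are separated by eigenvectors with sufficiently strong signal. Gu and Polyanskiy \cite{GP23} enlarged the range for symmetric models. For two and three symmetric communities there is no hard phase below the KS bound \cite{MNS15,MSS22,OAI26}. With more communities, exhaustive search can succeed below it \cite{BMNN16,AS18,CKPZ18}. Ricci-Tersenghi, Semerjian and Zdeborov\'a \cite{RSZ19} predicted that a gap in accuracy can persist above it as well.

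The other half of the picture says that these gaps cannot be closed. The evidence for it consists of lower bounds against particular classes of algorithms, such as low-degree polynomials \cite{HS17,SW25} and semidefinite programs \cite{BMR21}, and of consequences of the low-degree conjecture for the block model itself \cite{DHSS25,Li26}. Reductions from planted clique give hardness of community detection in regimes where the degree grows and the communities are small \cite{HWX15,BBH18}. We know of no reduction that gives a hard phase when the degree and the number of communities are both constant.

\subsection{Our Contribution}
We give such a reduction. The following is a consequence of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:intro}
Suppose that noisy $k$-XOR is hard, in the sense of Condition \ref{cond:xor}, for some $k\ge3$ and some constant noise rate. Then for every $\eps>0$ there is a block model, with equal expected community sizes and degrees, that has the following properties.
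\begin{enumerate}
\item A polynomial time algorithm can beat a random guess if and only if $d\lambda^2>1$.
\item Exhaustive search beats a random guess whenever $d\lambda^2\ge\eps$.
\item For $\eps\le d\lambda^2\le1/\eps$, the accuracy of any polynomial time algorithm is at most $2\eps+o(1)$ times the optimal accuracy.
\end{enumerate}
\end{theorem}

Thus the predicted phase diagram, including a sharp computational threshold and a hard phase on both sides of it, holds in an explicit family of models against all efficient algorithms. The theorem also answers, in the negative and under the same assumption, the question of whether optimal recovery can be made efficient in every block model far enough above the KS bound.

The result has limits. It concerns a specially designed model with a very large, though constant, number of communities, and it does not prove hardness for the symmetric model. Our model is a superposition of two parts. A parity part creates the gap, and a two-community part places the threshold exactly at the KS bound.

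The obstacle to a reduction is that a block model has only pairwise interactions, unlabelled edges, and Poisson degrees. A parity equation involves $k\ge3$ variables, and it cannot be encoded by a fixed gadget, because a sparse block model contains every finite tree with positive density. We instead give each vertex a hidden random codeword of a Hadamard code, and let its neighbors read noisy coordinates of it. Once the codeword is averaged out, what remains is a parity equation for each linear dependency among the coordinates that were read. Long dependencies can be simulated from the XOR instance. Short or overlapping dependencies cannot, and a linear number of them always occur. We make them subcritical and place each of their clusters inside one \emph{bundle} of vertices. The reduction knows all relative signs within a bundle, and the overall sign of the bundle is one variable of the XOR instance.

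Algebraic channels were used to separate thresholds on trees by Mossel and Peres \cite{MP03}, and to prove circuit lower bounds on trees by Moitra, Mossel and Sandon \cite{MMS20}. Our way of combining equations is the elementary step of \cite{BKW03}. Proposition \ref{prop:transfer} is a form of algorithmic contiguity in the sense of Li \cite{Li26}, obtained here from a reduction. The analysis of exhaustive search is a first moment argument in the manner of \cite{BMNN16,AS18}.

\subsection{Main Definitions}

\begin{definition}[Stochastic Block Model]
Let $P$ be a symmetric stochastic $q\times q$ matrix and let $d>0$. The vertices $v\in[n]$ receive independent uniform labels $\tau_v\in[q]$. Given the labels, each pair $uv$ is an edge of $G$ independently with probability $dqP_{\tau_u\tau_v}/n$. The \emph{accuracy} of an estimate $\hat\tau$ is
\[ \acc(\hat\tau)=\max_{\rho}\frac1n\#\{v:\rho(\hat\tau_v)=\tau_v\}, \]
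where $\rho$ ranges over permutations of $[q]$.
\end{definition}

A random guess has accuracy $1/q+o(1)$. Throughout, $P$ and $d$ are fixed and $n\to\infty$. We call an algorithm \emph{efficient} if it is computed by randomized circuits of polynomial size. This includes all randomized polynomial time algorithms.

\begin{definition}[Two Communities]
In the two-community model with parameters $(d,\lambda)$, the labels are $\omega_v\in\{\pm1\}$ and the edge probabilities are $d(1+\lambda\omega_u\omega_v)/n$. The corresponding broadcast process lives on a $\Pois(d)$ Galton--Watson tree, where a child has the label of its parent with probability $(1+\lambda)/2$. Let $E_R$ be the optimal probability of guessing the root label from the tree and the labels at depth $R$, and let $E_\infty=E_\infty(d,\lambda)=\lim_RE_R$.
\end{definition}

\begin{definition}[Noisy Parities]
Let $k\ge3$ and $\theta_0\in(0,1)$, and let $y\in\{\pm1\}^N$ be uniform. An \emph{equation} consists of independent uniform indices $i_1,\dots,i_k\in[N]$ and a sign $Y$. In the \emph{planted} case $Y=\xi\,y_{i_1}\cdots y_{i_k}$, where $\xi$ is an independent sign of mean $\theta_0$. In the \emph{null} case $Y$ is an independent uniform sign. An \emph{instance} is a list of $m=\lceil N\log^3N\rceil$ equations, independent given $y$.
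\end{definition}

\subsection{Conditions}
We use a single complexity assumption.

\begin{condition}\label{cond:xor}
For every efficient test, the difference between its probabilities of accepting a planted and a null instance with parameters $(k,\theta_0)$ tends to $0$ as $N\to\infty$.
\end{condition}

This is the noisy $k$-XOR, or sparse LPN, assumption. Versions of it go back to Feige \cite{F02} and Alekhnovich \cite{A03}, and it is a basis for cryptographic constructions \cite{ABW10}. Known polynomial time algorithms need about $N^{k/2}$ equations, and there are matching lower bounds for statistical algorithms and for sum-of-squares \cite{FPV18,KMOW17}. We need only $N\log^3N$ equations, and $k$ and the noise rate may be any constants.

\subsection{The Model}\label{sec:model}
Fix $k$, $\theta_0$ and $\eps\in(0,1/2)$. The greatest common divisor of $k$ and $2k-2$ is $1$ or $2$. We may therefore fix an even $w_0\ge4$ such that every even integer $w\ge w_0$ is a nonnegative integer combination of $k$ and $2k-2$. Let $\delta$ be an integer, sufficiently large in terms of $k,\theta_0,\eps$, and set
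\[ \theta=\min(\theta_0,\eps),\qquad L=2^{5\delta},\qquad M=\lfloor L/\delta^{w_0+3}\rfloor,\qquad \lambda=(2\eps M\delta)^{-1/2}. \]
In particular $d\lambda^2\le1/\eps$ is the same as $d\le 2M\delta$.

An \emph{address} is a triple $a=(t,\alpha,x)$ in $A=[M]\times\F_2^{5\delta}\times\{\pm1\}$. We call $t$ its \emph{slot}, $x$ its \emph{sign}, and $(t,\alpha)$ its \emph{class}. A \emph{rule} $h$ is a list of pairs $(z_t,b_t)\in\F_2^{5\delta}\times\{\pm1\}$, one for each $t\in[M]$. It assigns to every address the value
\[ h(t,\alpha,x)=x\,b_t\,(-1)^{\langle z_t,\alpha\rangle}. \]
Let $\Sigma$ be the set of pairs $\sigma=(a,h)$. A label is a pair $\tau=(\sigma,\omega)\in\Sigma\times\{\pm1\}$, so $q=2|\Sigma|$. We put $P=\kappa/q$, where
\begin{equation}\label{eq:kernel}
\kappa(\tau,\tau')=1+\frac\theta4\bigl(h(a')+h'(a)\bigr)+\lambda\omega\omega'.
\end{equation}

\subsection{Main Results}
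The proof has three steps. For an integer $K\ge0$, let $\mathbb P_K$ be the law of
\[ \bigl(G,\ (\omega_v)_{v\in[n]},\ \sigma_1,\dots,\sigma_K\bigr) \]
in the model \eqref{eq:kernel}. Let $\mathbb Q_K$ be the law of the same tuple when $(G,\omega)$ is the two-community model with parameters $(d,\lambda)$, and $\sigma_1,\dots,\sigma_K$ are uniform on $\Sigma$ and independent of everything else.

\subsubsection*{Step 1: The Reduction}
This step is unconditional and occupies Sections \ref{sec:stars} and \ref{sec:reduction}.

\begin{proposition}\label{prop:reduction}
Fix $d\le2M\delta$ and $K\ge0$, and let $N=\lfloor n/\log^2n\rfloor$. There is an efficient map on instances with $N$ variables whose output has the following properties.
\begin{enumerate}
\item On a planted instance, its law is within $o(1)$ of $\mathbb P_K$ in total variation.
\item On a null instance, for every fixed integer $j\ge1$, it lies in any event $\mathcal A$ with probability at most $2^j\mathbb Q_K(\mathcal A)+ML/j+o(1)$.
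\end{enumerate}
\end{proposition}

\subsubsection*{Step 2: Efficient Algorithms}
Under Condition \ref{cond:xor}, an efficient algorithm therefore sees only the two-community part of the model. In Section \ref{sec:efficient} we use this to find the best efficient accuracy.

\begin{proposition}\label{prop:efficient}
Assume Condition \ref{cond:xor} and let $d\le2M\delta$. Every efficient estimator has accuracy at most $2E_\infty/q+o(1)$ with high probability, and some polynomial time estimator attains this accuracy. If $d\lambda^2<1$, then every efficient test that accepts the Erd\H os--R\'enyi graph $G(n,d/n)$ with probability $o(1)$ also accepts $G$ with probability $o(1)$.
\end{proposition}

\subsubsection*{Step 3: Exhaustive Search}
The last step, in Section \ref{sec:search}, is again unconditional.

\begin{proposition}\label{prop:search}
If $d\lambda^2\ge\eps$, there is an estimator whose accuracy is at least $L/(3q)$ with high probability. There is also a test that distinguishes $G$ from $G(n,d/n)$ with both error probabilities $o(1)$.
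\end{proposition}

\subsection{Main Theorem}
Since $L/3\ge1/\eps$, Propositions \ref{prop:efficient} and \ref{prop:search}, together with Fact \ref{fact:spectrum} below, give the following.

\begin{theorem}\label{thm:main}
Let $k\ge3$, $\theta_0\in(0,1)$ and $\eps\in(0,1/2)$. There is a symmetric stochastic $q\times q$ matrix $P$, with distinct rows and all entries in $[(1-\eps)/q,(1+\eps)/q]$, whose nontrivial eigenvalue of largest modulus is $\lambda>0$, and whose block model has the following properties.
\begin{enumerate}
\item If $d\lambda^2\ge\eps$, some estimator has accuracy at least $1/(\eps q)$ with high probability, and some test distinguishes the model from $G(n,d/n)$ with vanishing error.
\item Under Condition \ref{cond:xor}, if $d\lambda^2\le1/\eps$, the best asymptotic accuracy of an efficient estimator is exactly $2E_\infty(d,\lambda)/q$.
\item Under Condition \ref{cond:xor}, if $d\lambda^2<1$, no efficient test distinguishes the model from $G(n,d/n)$ with vanishing error.
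\end{enumerate}
\end{theorem}

Theorem \ref{thm:intro} follows because $E_\infty\le1$, and $E_\infty>1/2$ exactly when $d\lambda^2>1$. For $d\lambda^2>1/\eps$, an algorithm can first delete edges at random to lower the degree.

\begin{remark}
The reduction adds only polynomial overhead, and $N=n^{1-o(1)}$. If Condition \ref{cond:xor} holds against circuits of size $\exp(N^c)$, then the same proof gives the lower bounds against circuits of size $\exp(n^{c'})$ for every $c'<c$.
\end{remark}

\subsection{Applications}
The theorem of \cite{CS21} asks that all communities be separated by eigenvectors with strong signal. Theorem \ref{thm:main} shows that, under Condition \ref{cond:xor}, this cannot be replaced by any model-independent lower bound on $d\lambda^2$. This remains so if the labels are uniform, the rows of $P$ are distinct, and all edge probabilities are nearly equal.

The theorem also gives a range of parameters in which belief propagation is exactly optimal among efficient algorithms, although it is far from optimal among all algorithms. The estimator that attains part (2) runs the algorithm of \cite{MNS16} for the labels $\omega$ and guesses the labels $\sigma$ at random.

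\section{Preliminaries}

Functions of a label are given the inner product of the uniform measure.

\begin{fact}[Spectrum]\label{fact:spectrum}
The matrix $P$ is symmetric and stochastic, has distinct rows, and satisfies $|qP_{\tau\tau'}-1|\le\eps$. The constants have eigenvalue $1$ and the function $\omega$ has eigenvalue $\lambda$. All other eigenvalues have modulus at most $\theta/(4\sqrt{ML})<\lambda$.
\end{fact}

\begin{proof}
For a class $p=(t,\alpha)$, let $f_p(\tau)$ be $\sqrt{ML}\,x$ if the address of $\tau$ has class $p$, and $0$ otherwise. Let $g_p(\tau)=b_t(-1)^{\langle z_t,\alpha\rangle}$. These functions, together with $1$ and $\omega$, are orthonormal, and
\[ \kappa(\tau,\tau')=1+\lambda\omega\omega'+\frac{\theta}{4\sqrt{ML}}\sum_p\bigl(g_p(\tau)f_p(\tau')+f_p(\tau)g_p(\tau')\bigr). \]
This gives the eigenvalues. A row determines $\omega$ and all $f_p(\tau)$ and $g_p(\tau)$, and hence determines $\tau$. The two inequalities hold for large $\delta$, since $|\kappa-1|\le\theta/2+\lambda$ and $L>\delta$.
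\end{proof}

\begin{fact}[Poisson Edges]\label{fact:poisson}
Given the labels, let $\tilde G$ be the multigraph with $\Pois(d\kappa(\tau_u,\tau_v)/n)$ edges between each pair $uv$, independently.
\begin{enumerate}
\item Merging parallel edges of $\tilde G$ gives a graph within $o(1)$ of $G$ in total variation, jointly with the labels.
\item Events of probability $o(1)$ for $(\tilde G,\tau)$ have probability $o(1)$ for $(G,\tau)$.
\end{enumerate}
The same holds for the two-community and Erd\H os--R\'enyi models.
\end{fact}

\begin{proof}
Let $p=O(1/n)$ be an edge probability. The $\chi^2$ divergence between Bernoulli variables of means $p$ and $1-e^{-p}$ is $O(p^3)$, and summing over pairs gives (1). The likelihood ratio of a Bernoulli variable of mean $p$ with respect to $\Pois(p)$ has second moment $e^p(1-p+p^2)\le e^{p^2}$. The product over all pairs is bounded, so Cauchy--Schwarz gives (2).
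\end{proof}

We use the following published results on the two-community model.

\begin{fact}[Two Communities]\label{fact:two}
Let $0<\lambda<1$.
\begin{enumerate}
\item We have $E_\infty=1/2$ if and only if $d\lambda^2\le1$ \cite{EKPS00,MNS15}.
\item If $d\lambda^2<1$, the graph is contiguous to $G(n,d/n)$ \cite{MNS15}.
\item There is a polynomial time estimator whose expected accuracy tends to $E_\infty$ \cite{MNS16,YP22}.
\end{enumerate}
\end{fact}

The matching upper bound on accuracy is due to \cite{MNS16}. We need it for a sample of vertices.

\begin{lemma}\label{lem:sample}
Let $(\hat\sigma,\hat\omega)$ be any estimate computed from $G$ and independent randomness. For fixed $K\ge1$ and $\eta>0$,
\[ \limsup_n\ \mathbb Q_K\Bigl(\tfrac1K\#\{v\le K:(\hat\sigma_v,\hat\omega_v)=(\sigma_v,\omega_v)\}\ge E_\infty/|\Sigma|+\eta\Bigr)\le e^{-2\eta^2K}. \]
This holds for any finite set $\Sigma$, including a single point.
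\end{lemma}

\begin{proof}
Fix $R$. The labelled balls of radius $R$ around $1,\dots,K$ converge in total variation to $K$ independent broadcast trees. Condition on $G$ and on the labels $\omega_u$ of all vertices at distance at least $R$ from $\{1,\dots,K\}$. The conditional law of the remaining labels is proportional to the product of the edge weights, times a factor coming from the non-edges. With high probability $\sum_u\omega_u=o(n)$, so this factor is constant up to $1+o(1)$.

Hence $\omega_1,\dots,\omega_K$ are asymptotically conditionally independent, and each has the posterior law of the root of its tree. The $\sigma_v$ are independent and uniform. It follows that the number of correct guesses is asymptotically dominated by a binomial variable with parameters $K$ and $E_R/|\Sigma|$. Apply Hoeffding's inequality and let $R\to\infty$.
\end{proof}

\section{Stars and their Dependencies}\label{sec:stars}

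In this section and the next, $d\le2M\delta$ and $K$ are fixed.

\subsection{A Signed Representation}
For each ordered pair $(c,v)$, including $c=v$, draw $\Pois(d/(2n))$ \emph{arcs} from $c$ to $v$, independently of the labels. We write $v(e)$ for the endpoint of an arc $e$. Given the labels, an arc $e$ from $c$ to $v$ receives an independent sign $s_e$ of mean $\theta h_c(a_v)$. Keep the arcs of sign $+1$, forget their directions, and delete loops. This gives a multigraph $G_1$ with independent Poisson edge counts of means
\[ \frac d{2n}\Bigl(1+\frac\theta2\bigl(h_u(a_v)+h_v(a_u)\bigr)\Bigr). \]
Let $G_2$ have independent Poisson edge counts of means $\frac d{2n}(1+2\lambda\omega_u\omega_v)$. Then $G_1\cup G_2$ is the multigraph $\tilde G$ of Fact \ref{fact:poisson}. If the signs $s_e$ are instead uniform and independent of everything else, then $G_1\cup G_2$ is the Poisson two-community model with parameters $(d,\lambda)$, and it is independent of $\sigma$.

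The \emph{layout} consists of the classes $(t_v,\alpha_v)$ of all vertices and the unsigned arcs. It is independent of the signs $x_v$ and of the rules.

\begin{definition}
For $c\in[n]$ and $t\in[M]$, the \emph{star} $(c,t)$ is the set of arcs from $c$ to vertices of slot $t$. A \emph{dependency} of a star is a nonempty subset $S$ of even size with $\sum_{e\in S}\alpha_{v(e)}=0$.
\end{definition}

\begin{lemma}\label{lem:star}
Given the layout and $(x_v)_{v\in[n]}$, the signs of different stars are independent. The signs of one star have density
\begin{equation}\label{eq:star}
1+\sum_{S}\theta^{|S|}\prod_{e\in S}s_e\,x_{v(e)}
\end{equation}
with respect to the uniform measure, where $S$ ranges over its dependencies.
\end{lemma}

\begin{proof}
The star $(c,t)$ uses only the pair $(z_t,b_t)$ of the rule $h_c$, and these pairs are independent and uniform. Given $(z_t,b_t)=(z,b)$, the density is
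\[ \prod_e\bigl(1+\theta s_ex_{v(e)}b(-1)^{\langle z,\alpha_{v(e)}\rangle}\bigr). \]
Expand the product. Averaging over $b$ removes the odd subsets, and averaging over $z$ removes the subsets with nonzero sum.
\end{proof}

\subsection{Bad Stars}
We call the star $(c,t)$ \emph{exposed} if $c\le K$. Any other star is \emph{free} if it has no dependency, \emph{simple} if it has exactly one dependency and this has size at least $w_0$, and \emph{bad} otherwise.

The \emph{shape} of a star is the list of classes of its endpoints, and it determines the dependencies. Let $n_p$ be the number of vertices of class $p$. Given the classes, each star of slot $t$ has $\Pois(dn_p/(2n))$ arcs of class $p=(t,\alpha)$, independently over stars and classes. Given the shapes, the endpoints are independent and uniform in their classes.

Let $\mathcal H$ be the bipartite multigraph, with the bad stars on one side and $[n]$ on the other, whose edges are the arcs of bad stars. A \emph{cluster} is the set of vertices of $[n]$ in a component of $\mathcal H$. Let $X$ be the number of cycles of $\mathcal H$, counting a pair of parallel edges as a cycle. The \emph{marked list} consists of $1,\dots,K$ and the endpoints of the arcs of exposed stars.

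\begin{lemma}\label{lem:regular}
With high probability the layout is \emph{regular}, meaning that
\begin{enumerate}
\item every class has at least $n/(2ML)$ vertices;
\item every cluster has at most $\log^{3/2}n$ vertices;
\item the marked list has at most $\log\log n$ entries, and they lie in distinct clusters.
\end{enumerate}
Moreover $\Prob(X>j)\le ML/j+o(1)$ for every $j\ge1$.
\end{lemma}

\begin{proof}
With high probability $n_p=(1+o(1))n/(ML)$ for all $p$, which gives (1). The shape of a star then converges to that of an ideal star, which has $\ell\sim\Pois(d/(2M))$ arcs with independent uniform vectors $\alpha$. In an ideal star, the sums over two distinct nonempty subsets are independent and uniform. Thus
\[ \Prob(\text{bad}\mid\ell)\le \ell^{w_0}/L+4^\ell/L^2. \]
As $d/(2M)\le\delta$ and $e^{3\delta}\le L$, there is a constant $C$ depending only on $w_0$ such that
\[ M\,\E[\ell(\ell-1);\text{bad}]\le M\Bigl(\frac{C\delta^{w_0+2}}L+\frac{16\delta^2e^{3\delta}}{L^2}\Bigr)\le\frac{C+16}\delta\le\frac14 . \]
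We can therefore fix $\gamma>0$ with $M\,\E[\ell(e^{\gamma(\ell-1)}-1);\text{bad}]\le\gamma/3$.

Adding a fixed vector to every $\alpha$ in a star preserves its dependencies, since they have even size. So all classes play the same role. By the law of large numbers, with high probability every class $p$ satisfies
\begin{equation}\label{eq:mgf}
\frac1{n_p}\sum_{e}\bigl(e^{\gamma(\ell(e)-1)}-1\bigr)\le\frac{2\gamma}5 .
\end{equation}
Here the sum is over the arcs of class $p$ in bad stars, and $\ell(e)$ is the size of the star containing $e$. Condition on classes and shapes with these properties.

For (2), explore a cluster one vertex at a time. To process a vertex of class $p$, find the arcs of unopened bad stars that end at it, open those stars, and add their other endpoints to the queue. During the first $s\le\log^2n$ steps, each unopened arc of class $p$ ends at the current vertex independently with probability at most $1/(n_p-s)$. By \eqref{eq:mgf}, the number $\zeta$ of vertices added in one step satisfies $\E[e^{\gamma\zeta}\mid\text{past}]\le e^{\gamma/2}$. A cluster with more than $s$ vertices requires at least $s$ additions in the first $s$ steps, which has probability at most $e^{-\gamma s/2}$. A union bound over starting vertices gives (2).

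For the cycles, let $n_pT_{pp'}$ be the number of ordered pairs of distinct arcs in a common bad star that have classes $p$ and $p'$. By \eqref{eq:mgf} and $e^u-1\ge u$, the rows of the $ML\times ML$ matrix $T$ sum to at most $1/2$. A cycle through $i$ stars is given by such a pair in each star, with the second arc of each pair sharing its endpoint with the first arc of the next. Two arcs of class $p$ share their endpoint with probability $1/n_p$. Hence the conditional mean of $X$ is at most $\sum_{i\ge1}\operatorname{tr}T^i\le ML$, and Markov's inequality applies.

Finally, the exposed stars have a bounded expected number of arcs. Their endpoints are uniform in their classes and are independent of $\mathcal H$ given the classes. The law of $\mathcal H$ is invariant under permutations of the side $[n]$. Together with (1) and (2), this gives (3).
\end{proof}

\section{The Reduction}\label{sec:reduction}

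\subsection{The Construction}
We are given an instance with $N=\lfloor n/\log^2n\rfloor$ variables and $m\sim n\log n$ equations. The real probabilities below can be approximated to within any inverse power of $n$, and we ignore the resulting error.

\subsubsection*{Two streams}
The first half of the equations forms a stream of equations of length $k$. Group the second half by their first index and pair them up within groups. Multiplying the signs in a pair cancels the common variable and gives an equation of length $2k-2$. The pairing depends only on the first indices. So this second stream also consists of independent equations with independent uniform indices. Their noise has mean $\theta_0^2$ in the planted case, and their signs are uniform in the null case. Each stream contains at least $m/5$ equations.

\subsubsection*{Part of the layout}
Draw the classes and the shapes. Draw the endpoints of all arcs, except for the arcs in the dependency of a simple star. This determines $\mathcal H$ and the marked list. Abort if the layout is not regular.

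\subsubsection*{Bundles}
Partition the vertices into $N$ \emph{bundles} as follows. Put every cluster that meets the marked list into bundle $1$. Then put the other clusters, one at a time, into a currently smallest bundle. By regularity each bundle has at most $3\log^2n$ vertices. Write $i(v)\in[N]$ for the bundle of $v$, and $\nu_p(i)$ for the fraction of the vertices of class $p$ that lie in bundle $i$. Then
\[ \nu_p(i)\le 6ML/N. \]

\subsubsection*{The remaining endpoints}
Let $S$ be the dependency of a simple star. Since $|S|$ is even and at least $w_0$, we can split $S$ into blocks of sizes $k$ and $2k-2$. Consider a block whose arcs have classes $p_1,\dots,p_\ell$. Read unused equations from the stream of length $\ell$, accepting one with indices $i_1,\dots,i_\ell$ with probability
\[ \prod_{j=1}^{\ell}\frac{N\nu_{p_j}(i_j)}{6ML}, \]
until one is accepted. Then choose the endpoint of the $j$th arc uniformly among the vertices of class $p_j$ in bundle $i_j$. The accepted indices are independent with laws $\nu_{p_j}$. Hence the endpoints are independent and uniform in their classes, as they should be.

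Multiply together the signs of the equations accepted for the blocks of $S$. In the planted case, the noise in this product has mean $\theta_0^u$, for a known integer $u\le|S|$. Multiply further by an independent sign of mean $\theta^{|S|}/\theta_0^u\le1$, and call the result $Y_S$.

\subsubsection*{Signs}
Draw independent uniform signs $r_v$ for $v\in[n]$, and treat each star as follows.
\begin{itemize}
\item For a free star, draw the $s_e$ uniformly.
\item For a simple star, draw them uniformly subject to $\prod_{e\in S}s_er_{v(e)}=Y_S$.
\item For a bad or exposed star, draw a uniform pair $(z,b)$. Then draw independent signs $s_e$ of means $\theta\,r_{v(e)}\,b\,(-1)^{\langle z,\alpha_{v(e)}\rangle}$.
\end{itemize}

\subsubsection*{Output}
Form $G_1$ from the arcs of sign $+1$. Draw $\omega$ and $G_2$ independently of everything so far, and let $G$ be $G_1\cup G_2$ with parallel edges merged. For $v\le K$, let $\sigma_v$ have address $(t_v,\alpha_v,r_v)$, and let its rule consist of the pairs $(z,b)$ drawn for its $M$ exposed stars. Output $(G,\omega,\sigma_1,\dots,\sigma_K)$.

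\subsection{Analysis}
Each equation read is accepted with probability at least $(6ML)^{-2k}$, so the expected number of equations read is $O(n)=o(m)$. At a cost of $o(1)$ in total variation we may thus suppose that both streams are infinite. The layout then has exactly the law described in Section \ref{sec:stars}, apart from the $o(1)$ probability of aborting. It is computed from the indices of the equations and from our own randomness. It is therefore independent of $y$, of the noise, and of $r$.

\begin{proof}[Proof of Proposition \ref{prop:reduction}(1)]
Condition on a regular layout and on $y$. The layout determines the bundles. Define
\[ x_v=r_v\,y_1\,y_{i(v)}. \]
Since $r$ is uniform, so is $x$, whatever the layout and $y$ may be. Given $x$ as well, the stars are treated independently. We check that each has the law it has in the model.

A free star has uniform signs, in agreement with \eqref{eq:star}. For a simple star, $Y_S$ has mean $\theta^{|S|}\prod_{e\in S}y_{i(v(e))}$. Because $|S|$ is even, the factors $y_1$ cancel, and $\prod_{e\in S}s_e$ has mean $\theta^{|S|}\prod_{e\in S}x_{v(e)}$. The signs are otherwise uniform, so we again obtain \eqref{eq:star}.

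The signs of a bad star have density \eqref{eq:star} with $r$ in place of $x$. All of its endpoints lie in one bundle, so $x_v/r_v$ is constant on them. Every dependency has even size, so the two densities are equal.

Finally, $x_v=r_v$ on bundle $1$, which contains the marked list. So the exposed stars, their pairs $(z,b)$, and the addresses of $1,\dots,K$ are generated exactly as in the model. Lemma \ref{lem:star} and Fact \ref{fact:poisson} complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}(2)]
Condition on a regular layout. We claim that the signs $s_e$ of all arcs, the signs $r_1,\dots,r_K$, and the pairs $(z,b)$ of the exposed stars have joint density at most $2^X$ with respect to the uniform measure.

The $Y_S$ are now independent and uniform. Hence the signs of the free and simple stars are uniform and independent of $r$ and of all other stars.

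Given $r$, the density of the signs of the bad stars is a product of factors \eqref{eq:star}, with $r$ in place of $x$. Expand this product and average over $r$. What remains is a sum of terms $\theta^{|F|}\prod_{e\in F}s_e$, over distinct sets $F$ of edges of $\mathcal H$. Each such $F$ has even degree at every star, because dependencies are even. It also has even degree at every vertex, because it survived the average. So $F$ lies in the cycle space of $\mathcal H$, which has at most $2^X$ elements. The density of the signs of the bad stars is thus at most $2^X$.

The product of the factors \eqref{eq:star} does not change if $r$ is negated on a whole cluster. The entries of the marked list lie in distinct clusters. So, given the signs of the bad stars, the values of $r$ on the marked list are independent and uniform. Each arc of an exposed star has its own entry in this list, and its sign is the value of $r$ there multiplied by a sign independent of $r$. These signs are therefore uniform, and are independent of $r_1,\dots,r_K$ and of the pairs $(z,b)$. This proves the claim.

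If all these variables were exactly uniform, the output would have law $\mathbb Q_K$ up to $o(1)$, by the description of the signed representation and Fact \ref{fact:poisson}. Splitting according to whether $X\le j$ and applying Lemma \ref{lem:regular} gives the stated bound.
\end{proof}

\section{Efficient Algorithms}\label{sec:efficient}

\begin{proposition}\label{prop:transfer}
Assume Condition \ref{cond:xor}, and fix $d\le2M\delta$ and $K\ge0$. For every efficiently decidable event $\mathcal A$ and every integer $j\ge1$,
\[ \limsup_n\mathbb P_K(\mathcal A)\le2^j\limsup_n\mathbb Q_K(\mathcal A)+\frac{ML}j. \]
In particular, if $\mathbb Q_K(\mathcal A)\to0$ then $\mathbb P_K(\mathcal A)\to0$.
\end{proposition}

\begin{proof}
Suppose the inequality fails. Choose a subsequence of $n$ that witnesses this and along which the values of $N$ are distinct. For these $N$, apply the map of Proposition \ref{prop:reduction} and accept if $\mathcal A$ occurs. This is an efficient test whose advantage does not tend to $0$.
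\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:efficient}]
Let $\hat\tau$ be an efficient estimator. Relabel the vertices by a uniform permutation before running it, and undo the relabelling afterwards. This does not change the law of its accuracy, and it makes the pairs $(\hat\tau_v,\tau_v)$ exchangeable. Let $\acc_K$ be the accuracy measured on the vertices $1,\dots,K$ alone, again maximized over permutations of the labels. Put $c=2E_\infty/q=E_\infty/|\Sigma|$ and fix $\eta>0$. Hoeffding's inequality for sampling without replacement gives
\begin{equation}\label{eq:hoeffding}
\Prob(\acc\ge c+2\eta)\le\mathbb P_K(\acc_K\ge c+\eta)+e^{-2\eta^2K}.
\end{equation}
The event on the right is efficiently decidable from $(G,\omega,\sigma_1,\dots,\sigma_K)$. Apply Lemma \ref{lem:sample} to each of the $q!$ estimators $\rho(\hat\tau)$. It shows that this event has limiting probability at most $q!\,e^{-2\eta^2K}$ under $\mathbb Q_K$. By Proposition \ref{prop:transfer},
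\[ \limsup_n\Prob(\acc\ge c+2\eta)\le(2^jq!+1)e^{-2\eta^2K}+\frac{ML}j . \]
Let $K\to\infty$ and then $j\to\infty$. This proves the upper bound.

For the lower bound, let $\hat\omega$ be the estimator of Fact \ref{fact:two}(3). In the two-community model its accuracy is at most $E_\infty+o(1)$ with high probability. This follows from the same sampling inequality and Lemma \ref{lem:sample}, with $\Sigma$ a single point. Its expected accuracy tends to $E_\infty$, so its accuracy tends to $E_\infty$ in probability.

The event that this accuracy is below $E_\infty-\eta$ is efficiently decidable from $(G,\omega)$. By Proposition \ref{prop:transfer} with $K=0$, it has probability $o(1)$ in the model \eqref{eq:kernel} as well. Completing $\hat\omega$ with independent uniform guesses $\hat\sigma_v$ gives accuracy at least $c-o(1)$.

Finally, let $d\lambda^2<1$. A test that accepts $G(n,d/n)$ with probability $o(1)$ accepts the two-community model with probability $o(1)$, by Fact \ref{fact:two}(2). If the test is efficient, Proposition \ref{prop:transfer} transfers this to $G$.
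\end{proof}

\section{The Exhaustive Algorithm}\label{sec:search}

We now prove Proposition \ref{prop:search}. By deleting edges at random we may assume that $d\lambda^2=\eps$, that is, $d=2\eps^2M\delta$. By Fact \ref{fact:poisson}(2) we may work with Poisson multigraphs.

\subsection{The Score}
Let $U$ be the first $n_1$ vertices, where $n_1$ is the largest multiple of $|A|$ not exceeding $n/2$. A \emph{candidate} is a map $a':U\to A$ that takes every value equally often. Since $|A|=2ML\le e^{8\delta}$, there are at most $e^{4\delta n}$ candidates.

Let $w=w_0+6$ and $\vartheta=(\theta/4)^w$. For $c\notin U$ and $t\in[M]$, list the addresses $a'_v$ of slot $t$ over the neighbors $v\in U$ of $c$, with multiplicity. Dependencies of this list are defined as for stars. If it has exactly one dependency, and this has size $w$, let $\Gamma_{c,t}$ be the product of the signs of the addresses in the dependency. Otherwise let $\Gamma_{c,t}=0$. The \emph{score} of $a'$ is
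\[ Z(a')=\prod_{c\notin U}\prod_{t\in[M]}(1+\vartheta\Gamma_{c,t}). \]
The algorithm finds a candidate of maximal score. It gives each $v\in U$ the address $a'_v$, together with an independent uniform rule and sign $\omega$. It labels the other vertices arbitrarily.

Condition on the labels. With high probability each label has frequency $(1+o(1))/q$, both in $U$ and outside it, and we assume this. Fix a candidate $a'$, which may depend on the labels. Let $\nu(\tau\mid a)$ be the fraction of the vertices with $a'_v=a$ that have true label $\tau$. The score is a function of the numbers of edges from each $c\notin U$ to each set $\{v:a'_v=a\}$. These numbers are independent Poisson variables with means $\mu(1+u_c(a))$, where
\[ \mu=\frac{dn_1}{n|A|},\qquad u_c(a)=\sum_\tau\bigl(\kappa(\tau_c,\tau)-1\bigr)\nu(\tau\mid a). \]
We measure how informative the candidate is by
\[ \Xi(a')=\frac q{|A|}\sum_{a,\tau}\nu(\tau\mid a)^2. \]

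\begin{lemma}\label{lem:true}
With high probability some candidate has score at least $e^{\delta^2n}$.
\end{lemma}

\begin{proof}
Choose, as a function of the labels, a candidate that agrees with the true addresses on all but $o(n)$ vertices of $U$. Then $u_c(a)=\frac\theta4h_c(a)+o(1)$ uniformly, since the other two terms of $\kappa-1$ average to $o(1)$ over the vertices with a given address.

In the limit, the list of $(c,t)$ has $\ell\sim\Pois(\delta')$ entries, where $\delta'=d/(2M)=\eps^2\delta$. The vectors $\alpha$ are independent and uniform. Given these, the signs are independent with means $\frac\theta4b_t(-1)^{\langle z_t,\alpha\rangle}$. On the event $\Gamma_{c,t}\ne0$, the mean of $\Gamma_{c,t}$ is therefore $\vartheta$, and the mean of $\log(1+\vartheta\Gamma_{c,t})$ is
\[ \tfrac{1+\vartheta}2\log(1+\vartheta)+\tfrac{1-\vartheta}2\log(1-\vartheta)\ge\vartheta^2/2. \]
For large $\delta$, this event has probability at least
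\[ \E\Bigl[\binom\ell w\Bigl(\frac1L-\frac{2^\ell}{L^2}\Bigr)\Bigr]=\frac{(\delta')^w}{w!\,L}\Bigl(1-\frac{2^we^{\delta'}}L\Bigr)\ge\frac{(\delta')^w}{2\,w!\,L}. \]
The factors of the score are independent and their logarithms are bounded. By the law of large numbers, with high probability
\[ \frac1n\log Z\ge\frac{M\vartheta^2(\delta')^w}{8\,w!\,L}-o(1). \]
Now $M/L\ge\delta^{-w_0-3}/2$ and $w=w_0+6$. So the first term is at least $\delta^3$ times a positive constant that depends only on $k,\theta_0,\eps$. It exceeds $2\delta^2$ for large $\delta$.
\end{proof}

\begin{lemma}\label{lem:false}
With high probability, every candidate with $\Xi(a')\le L$ has score less than $e^{\delta^2n}$. In the Erd\H os--R\'enyi model, with high probability every candidate has score less than $e^{\delta^2n}$.
\end{lemma}

\begin{proof}
Fix a candidate. If $u=0$, the signs in each list are uniform given the vectors $\alpha$, so $\E Z=1$. The likelihood ratio of $\Pois(\mu(1+u))$ with respect to $\Pois(\mu)$ has second moment $e^{\mu u^2}$. By Cauchy--Schwarz and Markov's inequality,
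\begin{equation}\label{eq:tail}
\Prob\bigl(Z\ge e^{\delta^2n}\bigr)\le e^{-\delta^2n/2}\,\E\sqrt Z\le\exp\Bigl(-\frac{\delta^2n}2+\frac\mu2\sum_{c,a}u_c(a)^2\Bigr).
\end{equation}
Put $\phi_a=q\,\nu(\cdot\mid a)$. Then $u_c(a)=(P\phi_a)(\tau_c)-1$, and $\Xi$ is the average of $\|\phi_a\|^2$ over $a$. As $\phi_a$ is a probability density, $|\langle\phi_a,\omega\rangle|\le1$. Fact \ref{fact:spectrum} therefore gives
\[ \|P\phi_a-1\|^2\le\lambda^2+\frac{\theta^2}{16ML}\|\phi_a\|^2. \]
Suppose that $\Xi\le L$. Using $d\lambda^2\le1$ and $d\le2M\delta$, we get for large $n$
\[ \mu\sum_{c,a}u_c(a)^2\le dn\Bigl(\lambda^2+\frac{\theta^2\,\Xi}{16ML}\Bigr)\le(1+\delta)n\le2\delta n. \]
Summing \eqref{eq:tail} over the candidates gives at most $\exp\bigl((5\delta-\delta^2/2)n\bigr)$, which tends to $0$. In the Erd\H os--R\'enyi model $u=0$ for every candidate, and the same bound holds.
\end{proof}

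\subsection{Accuracy}

\begin{proof}[Proof of Proposition \ref{prop:search}]
By Lemmas \ref{lem:true} and \ref{lem:false}, comparing the maximal score with $e^{\delta^2n}$ distinguishes the two models. The same lemmas show that, in the block model, the maximizer has $\Xi(a')>L$ with high probability.

For a label $\tau'$ with address $a$, put $D(\tau',\tau)=\nu(\tau\mid a)$. The rows of $D$ sum to $1$ and its columns sum to $1+o(1)$. So $D$ is within $o(1)$ of a doubly stochastic matrix. The rest of each label is guessed uniformly. Hence, with high probability, for every permutation $\rho$ the fraction of $v\in U$ with $\rho(\hat\tau_v)=\tau_v$ is
\[ \frac1q\sum_{\tau'}D(\tau',\rho(\tau'))+o(1). \]
By Birkhoff's theorem, $D$ is up to $o(1)$ an average of permutation matrices. Averaging the last display over these permutations gives
\[ \frac1q\sum_{\tau',\tau}D(\tau',\tau)^2+o(1)=\frac{\Xi(a')}q+o(1). \]
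Some permutation does at least as well as the average, and $|U|=(1/2-o(1))n$. The accuracy is therefore at least $L/(2q)-o(1)$, which exceeds $L/(3q)$ for large $n$.
\end{proof}

\end{document}
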